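\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\1{\mathbf{1}}
\def\AC{\mathcal{A}}
\def\DC{\mathcal{D}}
\def\EC{\mathcal{E}}
\def\GC{\mathcal{G}}
\def\HC{\mathcal{H}}
\def\MC{\mathcal{M}}
\def\NC{\mathcal{N}}
\def\PC{\mathcal{P}}
\def\TC{\mathcal{T}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\De{\Delta}
\def\pa{\partial}
\def\vt{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}

\begin{document}
\title{Non-uniqueness of Leray--Hopf solutions for unforced Navier--Stokes equations with generalized fractional time derivatives}
\author{Claude}
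\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the three-dimensional Navier--Stokes equations in which $\pa_t$ is replaced by the generalized Caputo derivative $D^{(\nu)}$. The tail of the L\'evy measure $\nu$ is only assumed to vary regularly at zero with an index $-\al$, $0<\al<1$. This covers the standard, multi-term, distributed-order and tempered derivatives of leading order $\al$. We show that an explicit compactly supported initial velocity of finite energy generates a continuum of suitable Leray--Hopf solutions, with no external force. The result is new already for the standard Caputo derivative, for each order. The proof is analytic. It combines the stationary operator-valued Feynman--Kac formula with an instability of log-periodic vortices.
\end{abstract}

\section{Introduction}

A measure $\nu$ on $(0,\infty)$ with $\int\min(1,y)\,\nu(dy)<\infty$ defines the generalized Caputo derivative
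\[
D^{(\nu)}u(t)=\int_0^\infty (u(t)-u(t-y))\,\nu(dy)=\frac{d}{dt}\int_0^t\bar\nu(t-s)(u(s)-u_0)\,ds .
\]
Here $\bar\nu(t)=\nu((t,\infty))$, and $u$ is extended to $t\le 0$ by its initial value $u_0$. The stable measure $\nu(dy)=-y^{-1-\al}dy/\Gamma(-\al)$ gives the usual Caputo derivative of order $\al\in(0,1)$.

Kolokoltsov \cite{Ko17} solved the linear problem $D^{(\nu)}u=A(t)u+g$ by a chronological operator-valued Feynman--Kac formula. He pointed to nonlinear equations, treated as fixed point problems, as a main application of such formulae. One of the most studied nonlinear examples is the time-fractional Navier--Stokes system in $\R^3$,
\begin{equation}\label{NS}
D^{(\nu)}u-\De u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
A \emph{suitable Leray--Hopf solution} on $[0,T]$ is a field $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ which, with $p=(-\De)^{-1}\dv\dv(u\otimes u)$, satisfies \eqref{NS} and the global and local energy inequalities
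\begin{equation}\label{energy}
\begin{gathered}
D^{(\nu)}\|u\|_{L^2}^2+2\|\nabla u\|_{L^2}^2\le0,\\
D^{(\nu)}|u|^2-\De|u|^2+2|\nabla u|^2+\dv\big((|u|^2+2p)u\big)\le 0 .
\end{gathered}
\end{equation}
These relations are understood in distributions for $t\in(-\infty,T)$, the terms without $D^{(\nu)}$ being zero for $t<0$. Convolving the first inequality with positive kernels gives the weaker integrated inequalities common in the literature. For instance, $\|u(t)\|^2+2I^{(\nu)}\|\nabla u\|^2(t)\le\|u_0\|^2$ a.e., where $I^{(\nu)}$ is the generalized fractional integral.

The aim of this paper is to show that such solutions are not unique. Our only assumption is that, for some $\al\in(0,1)$,
\begin{equation}\label{RV}
\lim_{t\to0}\bar\nu(\la t)/\bar\nu(t)=\la^{-\al},\qquad \la>0 .
\end{equation}
Let $(r,\theta,z)$ be cylindrical coordinates with the frame $e_r,e_\theta,e_z$. Fix a smooth $\chi:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ near $0$. For $A,b,M>0$ and $0<\be<1$ put
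\begin{equation}\label{datum}
U_0=A\,\frac{b+\cos(M\log r)}{r}\,e_\theta,\qquad u_0=\chi(r)\,\chi(z/r^{\be})\,U_0 .
\end{equation}
The field $u_0$ is divergence free, compactly supported and smooth outside the origin. It belongs to $L^2$ because $\int_0^1r^{\be-1}dr<\infty$.

\begin{theorem}\label{main}
For every $\al\in(0,1)$ there exist $A,b,M>0$ with the following property. Let $\nu$ satisfy \eqref{RV} and let $\be>0$ be small enough. Then, for some $T>0$, problem \eqref{NS} with the datum \eqref{datum} has a continuum of suitable Leray--Hopf solutions on $[0,T]$. No two of them coincide on any interval $(0,t_0)$, and all of them satisfy $|u(t,x)|\le C\bar\nu(t)^{1/2}$.
\end{theorem}

For the Caputo derivative, mild solutions of \eqref{NS} were constructed in \cite{CP}, and weak solutions in \cite{ZP}, \cite{LL}. Weak solutions for distributed orders are treated in \cite{Dist}, where uniqueness in dimension three is left open. The recent global well-posedness theorem of Allouba \cite{All} concerns a different system, with a fractional integral applied to the convection term.

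For the classical equations, Jia and \v Sver\'ak \cite{JS} proposed deriving non-uniqueness from the instability of a scale-invariant solution, and we follow this general plan. Albritton, Bru\'e and Colombo \cite{ABC} carried it out with an external force, building on the work of Vishik \cite{Vi}. From these papers we take the idea that an inviscid instability prevails at large amplitude. Without force, non-uniqueness was obtained with computer assistance by Hou, Wang and Yang \cite{HWY}, see also \cite{CIJP}, and by an analytic cascade construction in \cite{HQSZ}.

Those results do not apply to \eqref{NS}, and memory creates three specific difficulties. The evolution cannot be restarted from its present state. An eigenvalue $\la$ produces growth only if $|\arg\la|<\pi\al/2$. Finally, each Fourier mode of the datum decays only like $t^{-\al}$, so arbitrarily small scales remain active at positive times. In \eqref{datum}, the cosine produces eigenvalues close to the positive half-line, and the constant $b$ removes the instability of the innermost scales. The cusp $|z|\le r^\be$ makes the energy finite.

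Several other ideas are borrowed. Rapidly oscillating shear flows are known to be unstable, see \cite{BFY}. Flows varying slowly in one direction were used in \cite{CG}, and approximate solutions of high order in \cite{Gr}. Proving a priori estimates by rescaling to a Liouville theorem is standard, see \cite{Si}.

Sections \ref{secFK} and \ref{secW} contain the estimates that come from the Feynman--Kac formula. Section \ref{secR} treats the vortex generated by $U_0$ at a frozen time. In Section \ref{secS} we deduce linear non-uniqueness for the stable measure. Theorem \ref{main} is proved in Section \ref{secG}, and Section \ref{secE} lists examples.

\section{Preliminaries: subordinators and the Feynman--Kac formula}\label{secFK}

Let $S_s$ be the subordinator with Laplace exponent $\phi(\la)=\int(1-e^{-\la y})\nu(dy)$, and let $\si_t=\inf\{s:S_s>t\}$. The diffusion length at time $t$ is the increasing function
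\[
\tau=\tau(t)=\phi(1/t)^{-1/2}.
\]
For the stable measure, $\tau=t^{\al/2}$. By \eqref{RV} and Karamata's theorem \cite{BGT}, $\tau^{-2}\sim\Gamma(1-\al)\bar\nu(t)$ as $t\to0$. Fix $T_0$ such that $\tau^{-2}\le C\bar\nu$ on $(0,T_0]$. We always take $T\le T_0$; in the stable case $T_0$ is arbitrary.

\begin{prop}\label{sub}
(i) For all $s,t>0$ one has $\P(\si_t>s)\le e^{1-s/\tau^2}$ and $\P(\si_t\le s)\le2s/\tau^2$. Hence $\E\si_t^q\le C_q\tau^{2q}$ for $q>-1$.

(ii) For $q>-1$, $p\ge-2$ and $t\le T_0$,
\[
\E\int_0^{\si_t}s^q\,\tau(t-S_s)^p\,ds\le C_q\,\tau^{2q+2+p}.
\]
If $p\ge0$, this holds for all $t$, with $C_q$ independent of $\nu$.

(iii) Let $t_n\to0$, $h_n=\tau(t_n)$ and $S^n_s=S_{h_n^2s}/t_n$. The diffusion lengths $\tau_n(t)=\tau(t_nt)/h_n$ of these \emph{rescaled subordinators} converge locally uniformly to $t^{\al/2}$. For $s>0$, $S^n_s$ has a density $g^n_s$, which converges in $L^1$ to the stable density.
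\end{prop}

\begin{proof}
(i) Apply Markov's inequality to $e^{-S_s/t}$ and $1-e^{-S_s/t}$, using $\E e^{-S_s/t}=e^{-s/\tau^2}$.

(ii) For $p\ge0$ use (i) and monotonicity. In general, $\tau(t-S_s)^p\le C\tau^{p+2}\bar\nu(t-S_s)$. By the compensation formula \cite{Ber}, $\E\int_0^{\si_t}s^q\bar\nu(t-S_s)ds$ is the expectation of $\si_t^q$ on the event that $S$ crosses $t$ by a jump. Now use (i).

(iii) The exponents $\phi_n(\la)=\phi(\la/t_n)/\phi(1/t_n)$ converge to $\la^\al$. This gives the first claim and weak convergence of the laws. For $|\xi|\ge1$ and large $n$, Potter's bounds \cite{BGT} give
\[
\re\phi_n(i\xi)\ge c\,\frac{\bar\nu(t_n/|\xi|)-\bar\nu(2t_n/|\xi|)}{\bar\nu(t_n)}\ge c'|\xi|^{\al/2}.
\]
So the densities exist and converge pointwise, and then in $L^1$ by Scheff\'e's lemma.
\end{proof}

Let $\Pi$ be the Leray projection, and write $\dv(v\otimes w)=\sum_j\pa_j(v_jw)$. The stationary Feynman--Kac formula of \cite{Ko17} turns \eqref{NS} into
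\begin{equation}\label{mild}
u=u^0+B(u,u),
\end{equation}
where
\[
u^0(t)=\E\,e^{\si_t\De}u_0,\qquad B(v,w)(t)=-\E\int_0^{\si_t}e^{s\De}\Pi\dv(v\otimes w)(t-S_s)\,ds .
\]
The kernel $O_s$ of $e^{s\De}\Pi\dv$ satisfies $|O_s(x)|\le C(\sqrt s+|x|)^{-4}$, see \cite{LR}. Thus $\|O_s\|_{L^1}\le Cs^{-1/2}$, and for $1\le q\le\infty$, $p\ge-2$,
\begin{equation}\label{bil}
\sup_{t\le T}\tau^{-p-1}\|B(v,w)\|_{L^q}\le C\sup_{t\le T}\tau^{-p}\|v\otimes w\|_{L^q}.
\end{equation}
Since $e^{s\De}r^{-1}\le C/(\sqrt s+r)$, the datum \eqref{datum} satisfies
\begin{equation}\label{free}
|u^0|\le C_0/(\tau+r),
\end{equation}
with $C_0$ independent of $\be$.

\begin{prop}\label{LH}
There is $\ep_0>0$ such that every solution of \eqref{mild} on $(0,T]$ with $|u-u^0|\le\ep_0/\tau$ is a suitable Leray--Hopf solution.
\end{prop}

\begin{proof}
The field $v=u-u^0$ solves $v=f+B(v,v)$ with $f=B(u^0,u)+B(v,u^0)$. As $u^0\in L^\infty L^2$, \eqref{bil} gives $f\in L^\infty L^2$. For small $\ep_0$, the operator $B(v,\cdot)$ is a contraction both in $L^\infty L^2$ and for the norm $\sup\tau|w|$. The Neumann series shows that $u\in L^\infty L^2$.

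Consequently $\|u\otimes u\|_{L^2}^2\le C\tau^{-2}\le C\bar\nu(t)$, which is integrable. So $F=u\otimes u$ and $p$ belong to $L^2L^2$. Likewise $\|\nabla u^0\|_{L^2}\le C\,\E\si_t^{-1/2}\le C/\tau$ is square integrable.

Extend $F$ by zero to $t>T$, and extend $u$ by the right side of \eqref{mild} with this $F$. Its Laplace--Fourier transform satisfies
\[
(\phi(\la)+|\xi|^2)\,\hat u=\la^{-1}\phi(\la)\,\hat u_0-\widehat{\Pi\dv F},
\]
which is \eqref{NS}. Since $\re\phi\ge0$, Plancherel's theorem gives $\nabla B(u,u)\in L^2L^2$.

For $w$ smooth in time,
\[
2w\cdot D^{(\nu)}w-D^{(\nu)}|w|^2=\int|w(t)-w(t-y)|^2\nu(dy)\ge0 .
\]
Apply this to $u$ mollified in $t$ and $x$. Remove the mollification first in $t$ and then in $x$. This is possible because $u\in L^2H^1$ and $\De u-\dv F-\nabla p\in L^2H^{-1}$, and it yields
\[
D^{(\nu)}|u|^2\le2\cdot\1_{t>0}\,u\cdot(\De u-\dv F-\nabla p).
\]
This is the local inequality in \eqref{energy}. Test functions independent of $x$ are also allowed, and they give the global one.
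\end{proof}

\section{Preliminaries: weighted spaces and scaling limits}\label{secW}

For $\ga\ge3$ put
\[
\rho_\ga(t,z)=\tau^\ga(\tau+|z|)^{-3/2}.
\]
Let $X_\ga$ and $Y_\ga$ be the Banach spaces of Borel fields on $(0,T]\times\R^3$ with the norms $\sup|w|/\rho_\ga$ and $\sup|w|/\tau^\ga$. For a field $V$ with $|V|\le C_V/\tau$, the linearization of $B$ at $V$ is
\[
K_Vw=B(V,w)+B(w,V).
\]

\begin{prop}\label{weights}
(i) $K_V$ is bounded in $X_\ga$ and in $Y_\ga$. Its norms tend to zero as $\ga\to\infty$, uniformly in $T\le T_0$ and in $V$ with a given $C_V$.

(ii) If $f$ belongs to one of these spaces and vanishes near $t=0$, then $w-K_Vw=f$ has exactly one solution with the same properties. A solution of $w=K_Vw$ on $(0,t_0]$ extends uniquely to $(0,T]$, and the extension operator is bounded.

(iii) If $V$ is bounded, then $w=K_Vw$ has only the zero solution in these spaces.

(iv) $B$ is bounded from $X_\ga\times X_\ga$ to $X_{\ga+2}$.
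\end{prop}

\begin{proof}
The integral of $|O_s|$ over a horizontal plane at height $z'$ is at most $C(\sqrt s+|z'|)^{-2}$. For $R\ge0$,
\begin{equation}\label{conv}
\int_{|z'|\ge R\tau}\frac{(\tau+|z-z'|)^{-3/2}}{(\sqrt s+|z'|)^{2}}\,dz'
\le C\Big(\frac1{\sqrt s+R\tau}+\frac1{\tau\sqrt{1+R}}\Big)(\tau+|z|)^{-3/2}.
\end{equation}
Indeed, the region $\tau+|z-z'|\ge(\tau+|z|)/2$ gives the first term. In the remaining region $(\tau+|z|)/2\le|z'|\le2|z|$. It is empty unless $|z|\ge R\tau/2$, and it contributes at most $C(\tau+|z|)^{-2}\tau^{-1/2}$.

For $t'\le t$ we have $\rho_\ga(t',z)/\tau(t')\le(\tau(t')/\tau)^{\ga-5/2}\rho_\ga(t,z)/\tau$. Hence the norm of $K_V$ in $X_\ga$, and also in $Y_\ga$, is at most
\[
C\,C_V\sup_{t\le T}\ \E\int_0^{\si_t}\Big(\frac1{\tau\sqrt s}+\frac1{\tau^2}\Big)\Big(\frac{\tau(t-S_s)}{\tau}\Big)^{\ga-5/2}ds .
\]
This is finite by Proposition \ref{sub}. The part $s\le\ep\tau^2$ is $O(\sqrt\ep)$. For $s\ge\ep\tau^2$ we have $S_s\ge\eta t$ outside an event of probability at most $\exp\{-\ep\tau^2\bar\nu(\eta t)\}$. By \eqref{RV}, this probability tends to zero with $\eta$, uniformly in $t\le T_0$. So does the contribution of the event, by the Cauchy--Schwarz inequality. Finally, $\sup_{t\le T_0}\tau((1-\eta)t)/\tau(t)<1$. This proves (i).

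The fields vanishing for $t\le t_0$ form a $K_V$-invariant subspace, on which the norms with different $\ga$ are equivalent. So the first part of (ii) follows from (i). For the extension, use $f=\1_{t>t_0}K_V(\1_{t\le t_0}w)$.

If $V$ is bounded, the same estimate shows that $K_V$ raises $\ga$ by one, so (iii) follows from (i). It also gives (iv), since $\rho_\ga^2\le C\rho_{\ga+2}/\tau$.
\end{proof}

The next statement covers two situations. In the first, the subordinator and the time interval do not depend on $n$. In the second, $K^n$, $\tau_n$ and $\rho^n_\ga$ are built from rescaled subordinators on $(0,T/t_n]$, and the limit equation is the stable one on $(0,\infty)$.

\begin{prop}\label{limit}
Let $|V_n|\le C/\tau_n$, $V_n\to V$ a.e., and $\ell_n\to\ell\in[-\infty,\infty]$. Suppose that
\[
|w_n(t,x)|\le(1+|\ell_n|)^{3/2}\rho^n_\ga(t,z+\ell_n)
\]
and that $w_n-K^n_{V_n}w_n\to f$ locally uniformly. Then a subsequence of $w_n$ converges locally uniformly to a solution of $w-K_Vw=f$. This solution is bounded by $(1+|\ell|)^{3/2}\rho_\ga(t,z+\ell)$ if $\ell$ is finite, and by $\tau^\ga$ otherwise.
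\end{prop}

\begin{proof}
The operator $K^n_{V_n}$ convolves $V_n\otimes w_n+w_n\otimes V_n$ in $(t,x)$ with the kernel $-\int_0^\infty g^n_s(t)O_s(x)\,ds$. By Proposition \ref{sub} (i), (iii) and dominated convergence, these kernels converge in $L^1((0,R)\times\R^3)$ for each $R$.

The products $V_n\otimes w_n$ are uniformly bounded on each set $\{t\le R,\ |z|\le R'\}$. By \eqref{conv}, the region $|z|>R'$ contributes $o(1)$ on a fixed compact set as $R'\to\infty$, uniformly in $n$. Convolution with an integrable kernel makes a bounded family equicontinuous. The Arzel\`a--Ascoli theorem gives the subsequence, and dominated convergence gives the equation.
\end{proof}

\section{Time-homogeneous case: the frozen vortex}\label{secR}

In this section and the next, $\nu$ is stable. We study the vortex $U(t)=\E e^{\si_t\De}U_0$, which does not depend on $z$.

Recall that $\si_t$ has the law of $t^\al\si_1$. The density $\MC$ of $\si_1$ is smooth on $[0,\infty)$, $\MC'$ is integrable, and $\MC(0)=a_0:=1/\Gamma(1-\al)$. Its Laplace transform is the Mittag-Leffler function $E_\al(-x)=a_0/x+O(x^{-2})$, see \cite{Mai}. The finite signed measure $\mu=-a_0\de_0-\MC'(s)ds$ has Laplace transform $-xE_\al(-x)$, and so has total mass zero.

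On fields $\Om(r)\,re_\theta$, the heat flow acts as the radial heat flow in $\R^4$ applied to $\Om$. Let $\De_4$ be the Laplacian in $\R^4$ and $\Phi_s=\exp\{sM^{-2}\De_4\}$. Put
\[
N=\int_0^\infty\MC(s)\,\Phi_sr^{-2}\,ds,\qquad J=\int_0^\infty\MC(s)\,\Phi_sr^{-2+iM}\,ds,
\]
and $\Om=\Om^\varphi=bN+\re(e^{i\varphi}J)$. By scaling,
\begin{equation}\label{U}
U(t,x)=AM^{-2}t^{-\al}\,\Om^{\varphi(t)}\Big(\frac r{M\tau}\Big)\,re_\theta,\qquad\varphi(t)=M\log(M\tau).
\end{equation}
A prime on a function of $r$ denotes the derivative in $y=\log r$. The vorticity of $\Om\,re_\theta$ is $Z=2\Om+\Om'$.

\begin{prop}\label{profile}
(i) $N$ is decreasing, $N(0+)=\infty$, $N\le r^{-2}$ and $|N'|\le2N$. Moreover, $|J|\le\min(N,\|\mu\|)$.

(ii) As $M\to\infty$, locally uniformly in $r>0$,
\[
N\to r^{-2},\qquad r^{-iM}J\to a(r):=r^{-2}E_\al(-r^{-2}).
\]

(iii) For fixed $M$, the functions $\Om'$ and $Z'$ are continuous and bounded, and $Z'\to0$ as $r\to\infty$, uniformly in $\varphi$.
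\end{prop}

\begin{proof}
All claims about $N$ follow from $\Phi_sr^{-2}=r^{-2}(1-e^{-M^2r^2/4s})$ and $\MC(0)>0$; note that $r^2N$ increases. Positivity gives $|J|\le N$.

Integration by parts shows that $M^{-2}\De_4\int\MC(s)\Phi_sds=\int\Phi_s\,\mu(ds)$. Since $\De_4r^{iM}=iM(iM+2)r^{-2+iM}$,
\[
J=\frac{M^2}{iM(iM+2)}\int\Phi_sr^{iM}\,\mu(ds).
\]
Hence $|J|\le\|\mu\|$. With a standard normal vector $\Xi$ in $\R^4$,
\[
r^{-iM}\Phi_sr^{iM}=\E\Big(\frac{|x+\sqrt{2s}\,\Xi/M|}{|x|}\Big)^{iM}\to\E\,e^{i\sqrt{2s}\,\Xi\cdot x/r^2}=e^{-s/r^2},
\]
which proves (ii).

Finally,
\[
Z'=r^2\De_4\Om=M^2\int r^2\,\Phi_s\big[r^{-2}(b+\cos(My+\varphi))\big]\,\mu(ds).
\]
The integrand is bounded by $1+b$. As $r\to\infty$, it differs from $b+\cos(My+\varphi)$ by $o(1)$, and $\mu$ has mass zero. This proves the claims about $Z'$. By the divergence theorem, $\Om'=r^{-2}\int_0^rZ'(\tilde r)\,\tilde r\,d\tilde r$.
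\end{proof}

Put $\de=\cos(\pi\al/2)$ and fix an integer $m$ with
\[
k:=\sqrt{m^2-1}>4/\de .
\]
We consider perturbations with vorticity $\om(r)e^{im\theta}$, where $\om\in\HC=L^2(r\,dr)$. The stream function $\psi(r) e^{im\theta}$ solves $\psi''-m^2\psi=r^2\om$. It is given by $\psi=r^2\GC\om$, where
\[
(r\GC\om)(y)=-\frac1{2m}\int e^{-m|y-\tilde y|-(y-\tilde y)}(r\om)(\tilde y)\,d\tilde y .
\]
Since $\|\om\|_\HC=\|r\om\|_{L^2(dy)}$, the operator $\GC$ is bounded in $\HC$. It commutes with dilations, and it becomes compact when multiplied by a bounded function vanishing at $y=\pm\infty$. Also
\begin{equation}\label{psi}
|\psi|+|\psi'|\le Cr\|\om\|_\HC .
\end{equation}
The linearized Euler operator is
\[
L^\varphi=-im\Om+imZ'\GC,
\]
with the domain $\{\om\in\HC:N\om\in\HC\}$. For $\re\la>0$, the operator $(\la+im\Om)^{-1}Z'\GC$ is compact. So $\la-L^\varphi$ is Fredholm of index zero.

Write $\la=-imc$ with $\im c>0$. The eigenvalue problem is the Rayleigh equation
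\[
\psi''=\Big(m^2+\frac{Z'}{\Om-c}\Big)\psi .
\]
Its coefficient tends to $m^2$ at both ends. So at each end there is a line of solutions for which $(\psi,\psi')$ decays like $e^{-(m+o(1))|y|}$, and all other solutions grow at the opposite rate. By \eqref{psi}, $\la$ is an eigenvalue exactly when a nonzero solution decays at both ends.

Put $f=r(\Om-c)$, so that $f''=f+rZ'$. In the variables $\eta_1=\psi/f$ and $\eta_2=f^2\eta_1'$ the equation becomes
\begin{equation}\label{sys}
\eta_1'=r^{-2}P\eta_2,\quad\eta_2'=k^2r^2Q\eta_1,\qquad P=\langle(\Om-c)^{-2}\rangle,\quad Q=\langle(\Om-c)^2\rangle .
\end{equation}
For the Rayleigh equation the brackets can be ignored. To include its limits as $M\to\infty$, we allow $\Om(y)$ in \eqref{sys} to be a real random variable, locally bounded in $y$. The brackets then denote the mean.

\begin{prop}\label{evans}
Let $c$ range over a domain with compact closure in $\{\im c>0\}$.

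(i) Suppose that $\Om\ge2|c|$ for $y\le y_-$. Then \eqref{sys} has a unique solution $\eta^-$ with $\re(\eta_2\bar\eta_1)\ge0$ for $y\le y_-$ and $(\eta_1+\eta_2)(y_-)=1$. It is analytic in $c$.

(ii) Consider a sequence of such systems with a common $y_-$. Suppose their coefficients are locally uniformly bounded and, for each $c$, converge weakly in $y$ to those of another such system. Then the solutions $\eta^-$ converge locally uniformly in $(y,c)$.

(iii) If $|\Om|\le|c|/2$ for $y\ge y_+$, the same holds at the right end, with $-\eta_2/c^2$ in place of $\eta_2$. This defines a solution $\eta^+$.
\end{prop}

\begin{proof}
For $y\le y_-$ we have $|\arg(\Om-c)^{\pm2}|\le\pi/3$. Hence $|\arg P|,|\arg Q|\le\pi/3$, and $|PQ|\ge1/4$ by the Cauchy--Schwarz inequality. Every solution therefore satisfies
\begin{equation}\label{mono}
2\re(\eta_2\bar\eta_1)'\ge r^{-2}|P||\eta_2|^2+k^2r^2|Q||\eta_1|^2 .
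\end{equation}
Under the sign condition, the right side is integrable on $(-\infty,y_-]$. The Wronskian of two such solutions is then an integrable constant, so it is zero. This gives uniqueness.

Nonzero solutions with $\eta_1(-R)=0$ satisfy the sign condition on $[-R,y_-]$. Thus $|\eta|\le|\eta_1+\eta_2|$ at $y_-$, so they can be normalized and are then bounded at $y_-$. Letting $R\to\infty$ and using Montel's theorem proves (i).

In (ii), the same bound makes the solutions locally bounded and equicontinuous. Every limit solves the limit system and satisfies the conditions in (i). Part (iii) follows by the change $y\to-y$.
\end{proof}

The analytic function $\det(\eta^-,\eta^+)$ of $c$ is called the Evans function. Its zeros do not depend on $y_\pm$. Let $\EC_{M,\varphi}$ be the Evans function for $\Om^\varphi$. As $f'/f$ is bounded, the decaying solutions of the Rayleigh equation have $\eta_2\bar\eta_1\to0$. By \eqref{mono} they are multiples of $\eta^\pm$. Hence $-imc$ is an eigenvalue of $L^\varphi$ exactly when $\EC_{M,\varphi}(c)=0$.

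Let $\EC_b$ be the Evans function for $\Om=br^{-2}+a(r)\cos\Theta$, with $\Theta$ uniform on $[0,2\pi]$. By Proposition \ref{profile} (i), (ii), the points $y_\pm$ can be chosen independently of $\varphi$ and of large $M$. Moreover, $\Om^\varphi=br^{-2}+a(r)\cos(My+\varphi)+o(1)$. Proposition \ref{evans} gives
\begin{equation}\label{hom}
\EC_{M,\varphi}\to\EC_b\quad\text{as }M\to\infty,
\end{equation}
locally uniformly in $c$ and uniformly in $\varphi$.

\begin{prop}\label{zero}
For some $b\in(0,1)$, the function $\EC_b$ has an isolated zero in the sector $\Sigma=\{c:|\arg(-ic)|<\pi\al/2\}$.
\end{prop}

\begin{proof}
For $\Om=v+a\cos\Theta$ and $Y=(r\eta_1,\eta_2/r)$, system \eqref{sys} reads
\[
Y'=\AC(v,a)Y,\qquad\AC(v,a)=\begin{pmatrix}1&P\\k^2Q&-1\end{pmatrix}.
\]
This form, and the sign conditions of Proposition \ref{evans}, are preserved by shifts of $y$. Put $b=e^{-2l}$ and $\AC_0(c)=\AC(0,a_0)$. Since $a(r)=a_0+O(r^2)$,
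\begin{equation}\label{middle}
\AC(br^{-2},a(r))=\AC_0+O(e^{2y}+e^{-2(y+l)}),\qquad-l\le y\le0 .
\end{equation}
We shall show that solutions oscillate on this long interval and are reflected at both of its ends.

The eigenvalues of $\AC_0$ are $\pm\kappa$, where $\kappa^2=1+k^2PQ$. For $c=iq$, $q>0$, direct integration gives
\[
P=-q(a_0^2+q^2)^{-3/2},\qquad Q=a_0^2/2-q^2 .
\]
Thus $\kappa^2=1-5^{-3/2}k^2<0$ at $q=a_0/2$, while $\kappa^2>1$ at $q=a_0$. So the analytic function $\kappa^2(c)$ has a zero $c_*$ of odd order on the positive imaginary axis. In a small disc around $c_*$ we have $\|e^{y\AC_0}\|\le Ce^{|y|/2}$.

Let $Y^-$ be the left solution for $\AC(r^{-2},a_0)$, and $Y^+$ the right solution for $\AC(0,a(r))$. The functions $e^{-y\AC_0}Y^\mp$ solve linear equations with coefficients $O(e^{-|y|})$ as $y\to\pm\infty$. Hence
\[
v_-(c)=\lim_{y\to+\infty}e^{-y\AC_0}Y^-,\qquad v_+(c)=\lim_{y\to-\infty}e^{-y\AC_0}Y^+
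\]
exist, and they are analytic and nowhere zero in the disc. Neither can be an eigenvector of $\AC_0(c)$ for all $c$, since the eigenvalue would be an analytic square root of $\kappa^2$. So the functions $\det(v_\pm,\AC_0v_\pm)$ have isolated zeros.

Choose an imaginary point $c_1$ in the disc such that $\kappa(c_1)$ is imaginary and nonzero, $\kappa_1:=(d\kappa/dc)(c_1)\ne0$, and neither of $v_\pm(c_1)$ is an eigenvector. Let $l\to\infty$ along a sequence with $e^{l\kappa(c_1)}=1$, and take $c=c_1+w/l$ with $w$ bounded. Then $e^{y\AC_0(c)}$ is bounded for $|y|\le l$.

Let $Y_b^\pm$ be the solutions defining $\EC_b$, the left one being normalized after the shift by $l$. By Proposition \ref{evans}, $Y^-_b(\cdot-l)\to Y^-$ and $Y^+_b\to Y^+$ locally uniformly. By \eqref{middle} and variation of constants,
\[
Y^\mp_b(-l/2)=e^{\pm l\AC_0(c)/2}\,v_\mp(c_1)+o(1).
\]
Expanding $v_\pm(c_1)$ in the eigenvectors of $\AC_0(c_1)$, we obtain
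\[
\EC_b(c_1+w/l)\to C_+e^{\kappa_1w}+C_-e^{-\kappa_1w},\qquad C_+C_-\ne0,
\]
locally uniformly in $w$. The limit has isolated zeros, so Hurwitz's theorem completes the proof.
\end{proof}

\begin{theorem}\label{gap}
There exist $b,M,\zeta_*>0$ such that:

(i) every $L^\varphi$ has an eigenvalue $\zeta_0^\al$ with $\re\zeta_0>\zeta_*$;

(ii) the resolvents $(\zeta^\al-L^\varphi)^{-1}$ exist and are uniformly bounded for $\re\zeta=\zeta_*$ and $\varphi\in\R$.
\end{theorem}

\begin{proof}
We first show that there is no eigenvalue $-imc$ with $c\in\Sigma$ and $|c|\ge2\|\mu\|/\de$, whatever $M$ is. For $c\in\Sigma$ we have $|bN-c|\ge\de\max(bN,|c|)$. Put $h=\overline{(bN-c)}/(bN-c)$. By Proposition \ref{profile} (i), $|h'|\le4/\de$ and $|\Om-bN|\le|bN-c|/2$. The latter bound gives $\re(f^2h)\ge|f|^2/2$.

Multiplying $(f^2\eta_1')'=k^2f^2\eta_1$ by $h\bar\eta_1$ and integrating, we get
\[
\frac12\int|f|^2(|\eta_1'|^2+k^2|\eta_1|^2)\,dy\le\frac4\de\int|f|^2|\eta_1'||\eta_1|\,dy .
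\]
Since $k>4/\de$, this forces $\eta_1=0$.

Take $b$ from Proposition \ref{zero} and write the zero as $i\zeta_b^\al/m$, with $\re\zeta_b>0$. The zeros of $\EC_b$ in the upper half-plane are countable. So for some $\zeta_*\in(0,\re\zeta_b)$ the curve $\{i\zeta^\al/m:\re\zeta=\zeta_*\}\subset\Sigma$ contains none of them. Its part with $|c|\le2\|\mu\|/\de$ is compact.

By \eqref{hom} and Hurwitz's theorem, for large $M$ assertion (i) holds and no $L^\varphi$ has an eigenvalue $\zeta^\al$ with $\re\zeta=\zeta_*$. The resolvents exist by the Fredholm alternative. They are continuous in $(\zeta,\varphi)$ and periodic in $\varphi$. They are bounded for large $|\zeta|$, because $\re\zeta^\al\ge\de|\zeta|^\al$ and $L^\varphi$ is a bounded perturbation of a skew-adjoint operator.
\end{proof}

\section{Time-nonhomogeneous case: stable $\nu$}\label{secS}

Fix $b,M,\zeta_*$ from Theorem \ref{gap}, and let $T=1$. We now restore the viscosity and the dependence on time.

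\begin{theorem}\label{linear}
For all large $A$, the equation $w=K_Uw$ has a nonzero solution in $Y_5$.
\end{theorem}

\begin{proof}
We solve the linearized equation for all $t>0$ in a weighted space, with a source supported in $t\ge1$. The unstable eigenvalue will force the solution to be nonzero before the source acts.

Write $A=M^2n^\al$. By \eqref{U}, the linearized vorticity equation is
\begin{equation}\label{vort}
D^{(\nu)}\om-\De\om-n^\al t^{-\al}L(t)\om=0 .
\end{equation}
Here $L(t)$ is $L^{\varphi(t)}$ conjugated by the dilation of ratio $M\tau$, and $\De$ acts on $\om e^{im\theta}$. Put $t=e^{\vt/n}$ and $\om=e^{\zeta_*\vt}v$, and multiply by $n^{-\al}t^\al$. The equation becomes $\PC_nv=0$, where
\[
\PC_n=\DC_n-n^{-\al}e^{\al\vt/n}\De-L(e^{\vt/n}).
\]
With $\zeta=\zeta_*+i\xi$, the operator $\DC_n$ multiplies $e^{i\xi\vt}$ by
\[
n^{-\al}\,\Gamma(1+n\zeta)/\Gamma(1+n\zeta-\al)=\zeta^\al+O(1/n),
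\]
uniformly in $\xi\in\R$. Let $\DC$ be the multiplier $\zeta^\al$. Unmarked norms are those of $L^2(\R;\HC)$.

\emph{Step 1.} We claim that, for large $n$,
\begin{equation}\label{adj}
\|v\|\le C\|\PC_n^*v\|\quad\text{whenever }ve^{im\theta}\in C_c^\infty(\R;H^2(\R^2)),
\end{equation}
with $C$ independent of $n$. Suppose not, and fix a large $R$. The constants in this step do not depend on $R$.

Let $\chi_s(\vt)=R^{-1/2}\chi((\vt-s)/R)$. The symbol of $\DC$ is Lipschitz, so Plancherel's theorem gives
\[
\int\|[\DC^*,\chi_s]v\|^2ds\le CR^{-2}\|v\|^2,\qquad\int\|\chi_sv\|^2ds=\|\chi\|_{L^2}^2\|v\|^2 .
\]
Hence, along a sequence $n\to\infty$, there are $v_n$ supported in time intervals of length $2R$, with $\|v_n\|=1$ and $\|\PC_n^*v_n\|\le C/R$.

Shift these intervals to $[-R,R]$ and apply the corresponding unitary dilations in $r$. Along a subsequence, the coefficient of $\De$ tends to zero. The profiles differ from a fixed $\Om^\varphi$ by dilations tending to the identity and by phase shifts tending to zero. Let $v$ be a weak limit of $v_n$. Testing with functions supported in $r>0$, we get $(\DC-L^\varphi)^*v=g$ with $\|g\|\le C/R$. The Fourier transform in $\vt$ and Theorem \ref{gap} (ii) give
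\begin{equation}\label{small}
\|v\|\le C/R .
\end{equation}

On the other hand, consider $\langle\PC_n^*v_n,v_n\rangle$. Its real part, together with $\re\zeta^\al\ge\de|\zeta|^\al$, gives
\[
\|v_n\|_{H^{\al/2}(\R;\HC)}\le C,\qquad|\langle Z'\GC v_n,v_n\rangle|\ge c>0 .
\]
Its imaginary part then gives $\langle Nv_n,v_n\rangle\le C$. Since $N(0+)=\infty$ and $Z'(\infty)=0$, there is $\ep>0$ independent of $R$ such that $\|\1_{\ep<r<1/\ep}\GC v_n\|\ge c'>0$.

The operator $\1_{\ep<r<1/\ep}\GC$ is compact in $\HC$, and the $v_n$ are bounded in $H^{\al/2}$ with a common compact time support. So this inequality passes to the limit. For large $R$ it contradicts \eqref{small}, and \eqref{adj} follows.

\emph{Step 2.} By Theorem \ref{gap} (i), $L(1)^*e=\overline{\zeta_0^\al}\,e$ for a unit vector $e$ and some $\zeta_0$ with $\re\zeta_0>\zeta_*$. Put $F=\1_{[0,1]}(\vt)\exp\{(\zeta_0-\zeta_*)\vt\}\,e$. By \eqref{adj} and the Riesz theorem, there are weak solutions of $\PC_nv_n=F$ with $\|v_n\|\le C$.

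Suppose that $v_n$ vanishes for $\vt<0$ along a sequence $n\to\infty$. A weak limit $v$ also vanishes there, and it solves $(\DC-L(1))v=F$. Pairing with $e$, which is allowed since $C_c^\infty(0,\infty)$ is a core for $L(1)^*$, we find
\[
(\zeta^\al-\zeta_0^\al)\int_0^\infty\exp\{(\zeta_*-\zeta)\vt\}\langle v(\vt),e\rangle_\HC\,d\vt=\int_0^1\exp\{(\zeta_0-\zeta)\vt\}\,d\vt
\]
for $\re\zeta=\zeta_*$. After division by $\zeta^\al$, both sides lie in the Hardy space of the half-plane $\re\zeta>\zeta_*$. So the identity holds in that half-plane, and at $\zeta=\zeta_0$ it reads $0=1$.

Thus, for all large $n$, equation \eqref{vort} has a nonzero weak solution on $(0,1)$ with
\begin{equation}\label{flat}
\int_0^1t^{-2n\zeta_*}\|\om(t)\|_\HC^2\,\frac{dt}t<\infty .
\end{equation}

\emph{Step 3.} Let $W=\nabla^\perp(\psi e^{im\theta})$ be the corresponding velocity. By \eqref{psi}, $\|W\|_{L^\infty}\le C\|\om\|_\HC$. Equation \eqref{vort} says that
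\[
(D^{(\nu)}-\De)\operatorname{curl}W=-\operatorname{curl}\dv(U\otimes W+W\otimes U).
\]
All terms belong to $L^1(0,1;H^{-2}(\R^2))$, and by \eqref{flat} the function $\bar\nu*\om$ has zero trace at $t=0$. So Duhamel's formula applies. It shows that, for a.e.\ $t$, the bounded divergence free planar field $W-K_UW$ has zero curl. It is therefore constant in $x$. Being invariant under rotation by $2\pi/m$, it vanishes.

The $L^1$-norm in $x$ of the kernel of $B$ is $Ct^{\al/2-1}$, by scaling. Hence the function $g(t)=t^{-n\zeta_*}\|W(t)\|_{L^\infty}$, which lies in $L^2(dt/t)$, satisfies
\[
g(t)\le C\int_0^1(1-q)^{\al/2-1}q^{n\zeta_*+1-\al/2}g(qt)\,\frac{dq}q .
\]
The kernel belongs to $L^p(dq/q)$ for $1\le p<2/(2-\al)$. Finitely many applications of Young's inequality show that $g$ is bounded. Thus $W\in Y_5$ for large $n$, and its real or imaginary part is the required solution.
\end{proof}

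From now on such an $A$ is fixed. Define
\[
\ga_0=\sup\{\ga:\ w=K_Uw\text{ has a nonzero solution in }Y_\ga\}.
\]
By Theorem \ref{linear} and Proposition \ref{weights} (i), $5\le\ga_0<\infty$. By Proposition \ref{weights} (ii), $\ga_0$ does not depend on the time interval.

The solution just found does not decay in $z$, whereas $u_0$ resembles $U_0$ only near $z=0$. We therefore turn to the spaces $X_\ga$. We say that $K_V$ satisfies $(E_\ga)$ if
\[
\|w\|_{X_\ga}\le C\|w-K_Vw\|_{X_\ga}\quad\text{for all }w\in X_\ga\text{ vanishing near }t=0 .
\]
Call $\ga>\ga_0$ \emph{exceptional} if $w=K_Uw$ has a nonzero solution on $(0,\infty)\times\R^3$ with $|w|\le C\rho_\ga$ everywhere.

\begin{prop}\label{local}
(i) If $\ga_0<\ga<\ga_0+1/2$, then $K_U$ does not satisfy $(E_\ga)$.

(ii) There are at most countably many exceptional exponents.
\end{prop}

\begin{proof}
(i) Take a nonzero solution $w\in Y_{\ga'}$ with $\ga-1/2<\ga'\le\ga_0$. For $0<\ep<1$ and $j\in\Z$ put
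\[
w_j=\1_{\tau\le\ep}\1_{j\ep\le z<(j+1)\ep}\,w,\qquad f_j=\1_{\tau>\ep}K_Uw_j .
\]
Then $|w_j|\le C\ep^{\ga'-3/2}\rho_3(t,z-j\ep)$. The operator $K_U$ commutes with shifts of $z$ and is bounded in $X_3$. So $f_j$ obeys the same bound, and hence
\[
|f_j|\le C\ep^{\ga'-\ga+3/2}\rho_\ga(t,z-j\ep).
\]
If $(E_\ga)$ holds, the last bound is also valid for the solutions of $v_j-K_Uv_j=f_j$ that vanish for $\tau\le\ep$. Summation gives $\sum_j|v_j|\le C\ep^{\ga'-\ga+1/2}$. By uniqueness, $\sum_jv_j=\1_{\tau>\ep}w$. Letting $\ep\to0$ gives $w=0$, a contradiction.

(ii) Fix $\ga_1>\ga_0$, and let $\NC$ be the Banach space of complex solutions of $w=K_Uw$ in $X_{\ga_1}$. We claim that $\NC$ embeds compactly in $X_{\ga_1-1}$.

By Proposition \ref{limit}, it suffices to consider a bounded sequence $w_n\in\NC$ tending to zero locally uniformly. Suppose that $|w_n|\ge c\rho_{\ga_1-1}$ at points $(t_n,x_n)$. Then $t_n$ stays away from zero and $|x_n|\to\infty$. Shift $w_n$ by $x_n$, multiply it by $(1+|z_n|)^{3/2}$ and apply Proposition \ref{limit}. The limit is nonzero. If $r_n\to\infty$, it solves $w=K_0w=0$, because $|U|\le C/r$. If $r_n$ is bounded, then $|z_n|\to\infty$, and we get a solution of $w=K_Uw$ in $Y_{\ga_1}$. Both are impossible, which proves the claim.

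With $\Lambda=e^{2\pi/M}$ we have $U(t,x)=\Lambda U(\Lambda^{2/\al}t,\Lambda x)$. Using the extension from Proposition \ref{weights} (ii), define an operator in $\NC$ by
\[
\TC w(t,x)=\Lambda^{3/2}w(\Lambda^{2/\al}t,\Lambda x).
\]
Treating $\Lambda^{2/\al}t\le1$ and $\Lambda^{2/\al}t>1$ separately, we obtain
\[
\|\TC w\|_{X_{\ga_1}}\le\Lambda^{\ga_1}\|w\|_{X_{\ga_1}}+C\|w\|_{X_{\ga_1-1}}.
\]
So $\TC$ multiplies Kuratowski's measure of non-compactness by at most $\Lambda^{\ga_1}$. By Nussbaum's theorem \cite{Nus}, this factor bounds the essential spectral radius. Hence the spectrum of $\TC$ in $\{|\la|>\Lambda^{\ga_1}\}$ is countable.

If $\ga>\ga_1$ is exceptional, the dilates of the corresponding solution form a nonzero bounded two-sided orbit of $\Lambda^{-\ga}\TC$. The spectrum of $\TC$ must then meet the circle $|\la|=\Lambda^\ga$. It remains to let $\ga_1$ decrease to $\ga_0$.
\end{proof}

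\section{Time-nonhomogeneous case: regularly varying $\nu$}\label{secG}

We return to a general $\nu$ satisfying \eqref{RV} and to the datum \eqref{datum}. The first task is to construct one solution close to $u^0$, in spite of the instability.

\begin{prop}\label{base}
If $\be$ is small enough, then for some $T>0$ equation \eqref{mild} has a solution $\bar u$ on $(0,T]$ with $|\bar u-u^0|\le C\tau^{-1/2}$.
\end{prop}

\begin{proof}
For an integer $j\ge1$, let $\|v\|_{q,j}$ be the norm of $L^q(\R^2;H^j(\R))$, where $H^j$ refers to the variable $z$. Put $[v]_j=\|v\|_{2,j}+\tau\|v\|_{\infty,j}$. We claim that, for axisymmetric divergence free fields $v,w$ and $p+q\ge-1$,
\begin{equation}\label{gain}
[v]_{j+1}\le\tau^p,\quad[w]_{j+1}\le\tau^q\quad\Longrightarrow\quad[B(v,w)]_j\le C\tau^{p+q+1}.
\end{equation}

Indeed, $v_r=-r^{-1}\int_0^r\pa_zv_z\,\tilde r\,d\tilde r$. So $\|v_r\|_{\infty,j}\le C\|v\|_{2,j+1}$ by the Cauchy--Schwarz inequality, and similarly for $w$. Put $\tilde v=v-v_re_r$, $\tilde w=w-w_re_r$ and $F=v\otimes w-\tilde v\otimes\tilde w$. Each term of $F$ contains $v_r$ or $w_r$, and $H^j(\R)$ is an algebra. Hence $[F]_j\le C\tau^{p+q}$.

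Next, $\dv(\tilde v\otimes\tilde w)=\pa_z(v_z\tilde w)-r^{-1}v_\theta w_\theta e_r$. The last term is the horizontal gradient of
\[
\varpi(r,z)=\int_1^\infty(v_\theta w_\theta)(\la r,z)\,\frac{d\la}\la ,
\]
and $\|\varpi\|_{2,j+1}\le\|v_\theta w_\theta\|_{2,j+1}$ by Minkowski's inequality. Since $\Pi\nabla\varpi=0$,
\[
\Pi\dv(v\otimes w)=\Pi\dv F+\Pi G,\qquad G=\pa_z(v_z\tilde w-\varpi e_z),
\]
with $\|G\|_{2,j}\le C\tau^{p+q-1}$. The operator $e^{s\De}\Pi\dv$ has norm at most $Cs^{-1/2}$ for both $\|\cdot\|_{2,j}$ and $\|\cdot\|_{\infty,j}$. Also $\|e^{s\De}\Pi G\|_{2,j}\le\|G\|_{2,j}$ and $\|e^{s\De}\Pi G\|_{\infty,j}\le Cs^{-1/2}\|G\|_{2,j}$. Proposition \ref{sub} (ii) now gives \eqref{gain}.

By Proposition \ref{weights}, choose an integer $\ga\ge3$ such that $K_V$ has norm at most $1/2$ in $Y_\ga$ whenever $|V|\le(C_0+1)/\tau$. This choice does not depend on $\be$. Put $n=2\ga+3$ and assume that $\be(n+2)<1/4$.

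The $H^{n+2}$-norm of $u_0$ in $z$ is at most $Cr^{-1-\be(n+2)}\1_{r\le1}$, which belongs to $L^{8/5}(\R^2)$. So the norms $\|\cdot\|_{2,n+2}$ and $\|\cdot\|_{\infty,n+2}$ of $e^{s\De}u_0$ are at most $Cs^{-1/8}$ and $Cs^{-5/8}$, respectively. Therefore $[u^0]_{n+2}\le C\tau^{-1/4}$.

The iterates $u^{j+1}=u^0+B(u^j,u^j)$ are axisymmetric and divergence free. By \eqref{gain} and induction,
\[
[u^j-u^{j-1}]_{n+2-j}\le C\tau^{j/2},\qquad1\le j\le n+1 .
\]
Thus $|u^n-u^0|\le C\tau^{-1/2}$ and $|u^{n+1}-u^n|\le C\tau^{\ga+1}$. The field $\bar u=u^n+v$ solves \eqref{mild} if
\[
v=(u^{n+1}-u^n)+K_{u^n}v+B(v,v).
\]
For small $T$, \eqref{free} gives $|u^n|\le(C_0+1)/\tau$. By \eqref{bil}, the right side is then a contraction of the unit ball of $Y_\ga$, after a further decrease of $T$.
\end{proof}

Decrease $T$ so that $|\bar u-u^0|\le\ep_0/(2\tau)$. Then $\bar u\in L^\infty L^2$ by Proposition \ref{LH}. For $t_n\to0$, $h_n=\tau(t_n)$ and $x_n\in\R^3$, put
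\[
V_n(t,x)=h_n\bar u(t_nt,x_n+h_nx).
\]
This change of variables turns $K_{\bar u}$ into the operator $K^n_{V_n}$ of Proposition \ref{limit}.

\begin{prop}\label{hull}
(i) If $r_n/h_n\to\infty$, then $V_n\to0$ pointwise.

(ii) If $r_n=0$, then a subsequence of $V_n$ converges pointwise to a field which is either bounded or of the form $\la U(\la^{2/\al}t,\la x)$, $\la>0$. If $x_n=0$ and $h_n=e^{-2\pi n/M}$, the limit is $U$.
\end{prop}

\begin{proof}
The contribution of $\bar u-u^0$ to $V_n$ is $O(h_n^{1/2})$ for fixed $t$. So (i) follows from \eqref{free}. In (ii), the rescaled datum is
\[
A\,\frac{b+\cos(M\log(h_nr))}r\,\chi(h_nr)\,\chi\Big(\frac{z_nh_n^{-\be}+h_n^{1-\be}z}{r^\be}\Big)\,e_\theta .
\]
Pass to a subsequence along which $M\log h_n$ converges modulo $2\pi$ and $z_nh_n^{-\be}\to c\in[-\infty,\infty]$. The data are dominated by $C/r$ and converge a.e. If $c=0$, the limit is a dilate of $U_0$. Otherwise it vanishes for $r^\be<|c|$, so it is bounded.

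The heat flows of these data, at a fixed point $x$, are bounded by $Cs^{-1/2}$ and converge locally uniformly in $s>0$. By Proposition \ref{sub}, the rescaled passage times converge in law, and their inverse square roots are uniformly integrable. So the expectations converge.
\end{proof}

\begin{theorem}\label{alt}
(i) If $\ga_0<\ga<\ga_0+1/2$, then $K_{\bar u}$ does not satisfy $(E_\ga)$.

(ii) Let $\ga>\ga_0$ be non-exceptional. If $K_{\bar u}$ does not satisfy $(E_\ga)$, then $w=K_{\bar u}w$ has a nonzero solution in $X_\ga$.
\end{theorem}

\begin{proof}
(i) Suppose that $(E_\ga)$ holds. Let $v$ belong to the stable space $X_\ga$ on $(0,1]$ and vanish near $t=0$. Extend $f=v-K_Uv$ by zero to $t>1$. Rescale so that $V_n\to U$, and solve $v_n-K^n_{V_n}v_n=f$ by Proposition \ref{weights} (ii).

The estimate $(E_\ga)$ is invariant under rescaling, and $\rho^n_\ga/\rho_\ga\to1$ uniformly on the support of $f$. Hence $|v_n|\le C\|f\|_{X_\ga}\rho^n_\ga$ for large $n$. By Proposition \ref{limit} and uniqueness, a subsequence of $v_n$ tends to $v$ on $(0,1]$. So $K_U$ satisfies $(E_\ga)$, contrary to Proposition \ref{local} (i).

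(ii) Take $w_n$ with $\|w_n\|_{X_\ga}=1$ and $\|w_n-K_{\bar u}w_n\|_{X_\ga}\to0$. Choose points $(t_n,x_n)$ where $|w_n|\ge\rho_\ga/2$. We pass to subsequences freely.

Suppose that $t_n\to0$. Rescale around $x_n$ if $r_n/h_n\to\infty$, and around its projection on the axis if $r_n/h_n$ is bounded. Divide $w_n$ by $\rho_\ga(t_n,z_n)$. Proposition \ref{limit}, with $\ell_n=z_n/h_n$, gives a nonzero solution of the stable equation $w=K_Vw$ on $(0,\infty)$. By Proposition \ref{weights} (iii), $V$ is not bounded. By Proposition \ref{hull}, we may assume after a dilation that $V=U$. If $|\ell_n|\to\infty$, then $|w|\le C\tau^\ga$, contrary to $\ga>\ga_0$. If $\ell_n$ is bounded, a shift in $z$ shows that $\ga$ is exceptional.

Thus $t_n$ stays away from zero. If $|x_n|\to\infty$, the shifts of $\bar u$ by $x_n$ tend to zero in $L^2_{loc}$. Applied to the shifts of $(1+|z_n|)^{3/2}w_n$, Proposition \ref{limit} would give a nonzero solution of $w=K_0w=0$. So $x_n$ is bounded, and a locally uniform limit of $w_n$ is the required solution.
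\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ga_*$ be the supremum of those $\ga$ for which $w=K_{\bar u}w$ has a nonzero solution in $X_\ga$. It is finite by Proposition \ref{weights} (i). By Theorem \ref{alt} and Proposition \ref{local} (ii), $\ga_*>\ga_0\ge5$.

Put $\ga=\ga_*-1/2$, and take a nonzero solution $W\in X_\ga$ and a non-exceptional $\ga'\in(\ga_*,\ga_*+1)$. Then $W\notin X_{\ga'}$, and $K_{\bar u}$ satisfies $(E_{\ga'})$ by Theorem \ref{alt} (ii).

Let $X^0$ be the closure in $X_{\ga'}$ of the fields vanishing near $t=0$. In $X^0$, the operator $I-K_{\bar u}$ is bounded below, and it has dense range by Proposition \ref{weights} (ii). So it is invertible. Since $\ga<\ga'<\ga+2$, we have $X_{\ga+2}\subset X^0\subset X_\ga$. By Proposition \ref{weights} (iv) and the contraction principle, the equation
\[
v=(I-K_{\bar u})^{-1}B(\ep W+v,\ep W+v)
\]
has a solution $v_\ep=O(\ep^2)$ in $X^0$ for every small real $\ep$. The field
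\[
u_\ep=\bar u+\ep W+v_\ep
\]
solves \eqref{mild} and satisfies $|u_\ep-u^0|\le\ep_0/\tau$. By Proposition \ref{LH}, it is a suitable Leray--Hopf solution. By \eqref{free}, $|u_\ep|\le C/\tau\le C\bar\nu^{1/2}$.

If $u_\ep=u_{\ep'}$ on $(0,t_0)$, then $(\ep-\ep')W=v_{\ep'}-v_\ep$ there. For $\ep\ne\ep'$ this would give $W\in X_{\ga'}$, which is false.
\end{proof}

\begin{remark}
(i) By \eqref{bil}, two solutions of \eqref{mild} for which $\sup\tau|u|$ is small enough must coincide. Theorem \ref{main} shows that smallness cannot be replaced by boundedness.

(ii) The datum \eqref{datum} is singular at the origin. The theorem says nothing about smooth data, or about measures with slowly varying tails.
\end{remark}

\section{Basic examples}\label{secE}

(i) \emph{The Caputo derivative} of order $\al\in(0,1)$ has $\bar\nu(t)=t^{-\al}/\Gamma(1-\al)$. The solutions satisfy the scale-invariant bound $|u|\le Ct^{-\al/2}$, so they belong to $L^q(0,T;L^\infty)$ for all $q<2/\al$. The symmetry $u\mapsto\la u(\la^{2/\al}t,\la x)$ gives non-uniqueness on any prescribed finite time interval. It also gives non-uniqueness for data of arbitrarily small energy.

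(ii) \emph{Multi-term and distributed-order derivatives.} Let $\varsigma$ be a finite positive measure on $(0,\al]$ whose support contains $\al<1$. The mixture of Caputo derivatives of orders $q$ with the weight $\varsigma(dq)$ has
\[
\bar\nu(t)=\int\frac{t^{-q}}{\Gamma(1-q)}\,\varsigma(dq).
\]
As $t\to0$ this integral concentrates at $q=\al$, so \eqref{RV} holds whether or not $\varsigma$ has an atom there.

(iii) \emph{Tempered and truncated derivatives}, with $\nu(dy)=e^{-y}y^{-1-\al}dy$ or $\nu(dy)=\1_{y<1}y^{-1-\al}dy$, satisfy \eqref{RV}, since only small jumps matter.

(iv) \emph{Purely atomic measures} are allowed too. For $\nu=\sum_{j\ge1}\de_{j^{-1/\al}}$ one has $\bar\nu(t)\sim t^{-\al}$, and \eqref{NS} becomes a system with infinitely many discrete delays.

\end{document}
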